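\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sll}{\mathfrak{sl}(2)}
\newcommand{\osp}{\mathfrak{osp}(1|2)}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
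\DeclareMathOperator{\ad}{ad}

\title{Grothendieck rings of finite dimensional Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We describe the Grothendieck ring of finite dimensional representations of an arbitrary finite dimensional complex Lie superalgebra by Weyl group symmetry and divisibility conditions along lines of roots. The first step is a reduction to rank one. It holds also for connected algebraic supergroups in any characteristic other than 2, and gives modular versions of the Sergeev--Veselov theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The characters of a complex semisimple Lie algebra span the ring $\Z[P]^W$ of Weyl group invariants in the group ring of the weight lattice. Since $W$ is generated by reflections, this classical fact can be put as follows.

{\it An element of $\Z[P]$ is a virtual character if and only if it is a virtual character of every Levi subalgebra of semisimple rank one.}

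Sergeev and Veselov \cite{SV} found the ring of supercharacters of the basic classical Lie superalgebras. It is cut out of the Weyl group invariants by one condition for each isotropic root, which has to be modified for $\mathfrak{psl}(2|2)$. Analogous results were obtained for the periplectic series by Im, Reif and Serganova \cite{IRS} and for the characters of the queer series by Reif \cite{Reif}. Gorelik \cite{G} stated the isotropic root conditions for all quasireductive superalgebras, and gave a new proof of their sufficiency in the Kac--Moody and queer cases. Gorelik, Serganova and Sherman \cite{GSS} studied the restriction to a Cartan subalgebra with non-zero odd part, and identified the reduced Grothendieck ring of $\q(n)$, tensored with $\mathbb Q$, with a ring of invariants. These descriptions concern particular families in characteristic zero, and rely on what is known about their highest weights or characters.

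Here we solve the problem for {\it every} finite dimensional complex Lie superalgebra $\g=\g_\ev\oplus\g_\od$. It need not be simple, its even part need not be reductive, and no invariant form is required.

Let $K(\g)$ be the Grothendieck ring of finite dimensional $\g$-modules, $\Pi$ the class of the odd trivial module, and $K_\pm(\g)=K(\g)/(\Pi\mp1)$. The ring studied in \cite{SV} is $K_-(\g)$. Let $\h$ be a Cartan subalgebra and $\g=\h\oplus\bigoplus_{\beta\in\Delta}\g^\beta$ the root decomposition. To each {\it root line} $\ell=\mathbb Q\beta$, $\beta\in\Delta$, corresponds the rank one subalgebra
$$\g_\ell=\h\oplus\bigoplus_{\beta\in\Delta\cap\ell}\g^\beta .$$
Restriction embeds $K(\g)$ and all $K(\g_\ell)$ into $K(\h)$.

\medskip
{\bf Theorem 1.} {\it We have $K(\g)=\bigcap_\ell K(\g_\ell)$, and likewise for $K_\pm$. The same is true for every affine algebraic supergroup with smooth connected even part over an algebraically closed field of characteristic different from $2$.}
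\medskip

Over $\C$ the right hand side can always be computed. Let $P_0$ and $W_0$ be the weight group and the Weyl group of the reductive Lie algebra $\g_\ev/[\g_\ev,\rad\g_\ev]$. Extend a weight $\nu$ by zero on the root spaces of $\g_\ev$ and put
$$B_\nu(x,y)=\nu([x,y]),\qquad x,y\in\g_\od .$$
Let $\rho(\nu)$ be the rank of $B_\nu$ on $\h_\od$, and let $d(\nu)=2^{\lceil\rho(\nu)/2\rceil}$.

For a root line $\ell$ choose a generator $\alpha$ of the group generated by $\Delta\cap\ell$. A coset $\Lambda=\lambda+\Z\alpha\subset P_0$ is called a {\it string}. If $W_0$ contains the reflection in a root lying on $\ell$, let $\mu$ be the midpoint of $\lambda$ and its mirror image. Otherwise let $\mu=\lambda$. Denote by $r_j$ the rank of the pairing $B_\mu:\g_\od^{j\alpha}\times\g_\od^{-j\alpha}\to\C$ and set
\begin{equation}\label{D}
D_\Lambda=\prod_{j>0}(1+\Pi e^{-j\alpha})^{r_j},\qquad D^\pm_\Lambda=\prod_{j>0}(1\pm e^{-j\alpha})^{r_j}.
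\end{equation}
Writing $f_\Lambda$ for the part of $f=\sum c_\lambda e^\lambda$ supported in $\Lambda$, define
\begin{equation}\label{Jpm}
J_\pm(\g)=\{f\in\Z[P_0]^{W_0}:\ d(\lambda)\mid c_\lambda\ \text{for all }\lambda,\quad D_\Lambda^\pm\mid f_\Lambda\ \text{for all strings }\Lambda\}.
\end{equation}

\medskip
{\bf Theorem 2.} {\it Let $\g$ be any finite dimensional complex Lie superalgebra.

1) The character map is an isomorphism $K_+(\g)\to J_+(\g)$.

2) If $d=1$ on $P_0$, for instance if $\h_\od=0$, then the supercharacter map is an isomorphism $K_-(\g)\to J_-(\g)$.

3) Restriction to $\h$ is an isomorphism of the full ring $K(\g)$ onto the ring $J(\g)\subset K(\h)$ of section 4, which is defined by a version of \eqref{Jpm} that records parity.}
\medskip

Part 2) contains the main theorem of \cite{SV}, and $\mathfrak{psl}(2|2)$ is no longer an exception. Examples, including superalgebras of Cartan type, are given in section 7. In section 8 we compute the rings for the basic classical, periplectic and queer supergroups in odd characteristic.

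The proof of Theorem 1 uses no information about dominant weights. We expand a given element in infinitely many irreducible highest weight characters, and show that the expansion does not change when the Borel subalgebra crosses a wall. Its terms then have highest weights in all directions, so they are finite dimensional.

Several ingredients have earlier sources. Wall crossing is a form of Serganova's odd reflections. Subalgebras attached to root lines were used by Penkov and Serganova \cite{PS} to study generic modules, and their group analogues are studied by Zubkov \cite{Z}. A result similar in form to Theorem 1 is the description of $q$-characters of quantum affine algebras by Frenkel and Mukhin \cite{FM}. In rank one we induce from stabilizers of abelian ideals, as in the orbit method (cf. \cite{Kac,S}).

\section{Grothendieck rings and weight modules}

Until section 8 the ground field is $\C$. Modules are $\Z_2$-graded and morphisms are even.

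Fix a Cartan subalgebra $\h_\ev$ of $\g_\ev$ and let $X=(\h_\ev/[\h_\ev,\h_\ev])^*$. A {\it weight module} is a direct sum $M=\bigoplus_{\lambda\in X}M^\lambda$ of finite dimensional generalized eigenspaces of $\h_\ev$. Every finite dimensional module is of this kind, and its weights lie in the subgroup $P_0\subset X$. The zero weight space $\h$ of $\g$ is nilpotent by Engel's theorem, and $\Delta$ is the set of the non-zero weights of $\g$.

Each $M^\lambda$ is an $\h$-module. We write $[M]=\sum_\lambda[M^\lambda]$ for the resulting, possibly infinite, sum of elements of $K(\h)$. The support of such a sum is the set of weights with non-zero components. The maps $\ch$ and $\sch$ send $[M]$ to $\sum\dim M^\lambda\,e^\lambda$ and $\sum\operatorname{sdim}M^\lambda\,e^\lambda$.

We use Kac's classification of simple Lie superalgebras \cite{Kac}, complete reducibility of finite dimensional $\osp$-modules, and the following two results.

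\smallskip
{\bf (A)} (Kac \cite{Kac}, Sergeev \cite{S}.) {\it A Lie superalgebra is solvable if and only if its even part is solvable. If $\n$ is nilpotent and $\nu$ is a character of $\n_\ev$, then up to parity change there is exactly one simple finite dimensional $\n$-module of generalized weight $\nu$. Its dimension is $2^{\lceil r/2\rceil}$, where $r$ is the rank of the form $\nu([x,y])$ on $\n_\od$.}

\smallskip
{\bf (B)} (Kac \cite[Theorem 6]{Kac}, Cheng \cite{Ch}.) {\it A semisimple Lie superalgebra $\fa$ lies between $S=\bigoplus_i\s_i\otimes A_i$ and
$$\Der S=\bigoplus_i(\Der\s_i\otimes A_i+1\otimes\Der A_i),$$
where the $\s_i$ are simple and the $A_i$ are Grassmann algebras. The image of $\fa$ in each $\Der A_i$ is transitive, that is, the constant terms of its elements span all the partial derivatives.}
\smallskip

By (A) there is a simple $\h$-module $C(\nu)$ of each weight $\nu\in X$. It is unique up to parity change and has dimension $d(\nu)$. In particular $\ch$ identifies $K_+(\h)$ with $\bigoplus_\nu d(\nu)\Z e^\nu$.

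\section{Root lines and reduction to rank one}

In this section we prove Theorem 1 for Lie superalgebras. We may assume that $\Delta\ne\emptyset$. Given $f\in K(\h)$, choose a finitely generated subgroup $\Gamma\subset X$ containing $\Delta$ and $\supp f$. The weights of a simple module lie in one coset of $\Gamma$, so we only need modules with weights in $\Gamma$.

Any $\gamma\in\Hom(\Gamma,\Z)$ gives a decomposition $\g=\n_\gamma^-\oplus\g_\gamma\oplus\n_\gamma^+$ according to the sign of $\gamma$. We call $\gamma(\lambda)$ the {\it level} of $\lambda$, and call $\gamma$ {\it regular} if $\g_\gamma=\h$. For a simple finite dimensional $\g_\gamma$-module $E$, let $L_\gamma(E)$ be the unique simple quotient of the module induced from $\g_\gamma\oplus\n_\gamma^+$, with $\n_\gamma^+$ acting on $E$ by zero. The PBW theorem gives two standard properties.

\smallskip
(a) The levels of $L_\gamma(E)$ are finite dimensional $\g_\gamma$-modules and the top level is $E$. Every weight is obtained from a weight of $E$ by adding roots of negative level.

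(b) If $\gamma$ is regular, then a simple weight module whose levels are bounded above is isomorphic to $L_\gamma(E)$, where $E$ is its top level.
\smallskip

An {\it expansion} of $f$ is a formal sum $\sum c_LL$, $c_L\in\Z$, over the isomorphism classes of simple weight modules, with two properties: each weight occurs in only finitely many $L$ with $c_L\ne0$, and $\sum c_L[L]=f$. The weights of the modules with $c_L\neq0$ are called the weights of the expansion. The expansion is {\it $\gamma$-bounded} if $\gamma$ is bounded above on them.

\begin{lemma}\label{unique}
Let $\gamma$ be regular. Then $f$ has at most one $\gamma$-bounded expansion, and all its weights satisfy $\gamma\le\max\gamma(\supp f)$.
\end{lemma}

\begin{proof}
Take a non-zero $\gamma$-bounded sum $\sum c_LL$, and let $m$ be the highest level of its weights. By (b), the level $m$ part of $\sum c_L[L]$ is a non-trivial combination of pairwise non-isomorphic simple $\h$-modules. It is therefore non-zero. Apply this to an expansion of $f$ and to the difference of two expansions.
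\end{proof}

In particular, $K(\g)$ and all $K(\g_\ell)$ embed into $K(\h)$.

\begin{lemma}\label{wall}
Suppose that $\g_\gamma=\g_\ell$ and $f\in K(\g_\ell)$. Then $f$ has an expansion which is $\gamma'$-bounded for all regular $\gamma'$ that agree with $\gamma$ in sign on $\Delta\setminus\ell$.
\end{lemma}

\begin{proof}
Put $f_0=f$. Suppose that the $\gamma$-levels of $f_i$ are bounded above and that the part of $f_i$ of each level belongs to $K(\g_\ell)$. If $f_i\neq0$, write its top part as a finite sum $\sum c_E[E]$ over simple finite dimensional $\g_\ell$-modules and put
$$f_{i+1}=f_i-\sum c_E[L_\gamma(E)].$$
By (a), $f_{i+1}$ has the same properties as $f_i$, and its top level is lower. So the subtracted terms form an expansion of $f$.

Let $m=\max\gamma'(\supp f)$, and assume that $\gamma'\le m$ on $\supp f_i$. Lemma \ref{unique}, applied to $\g_\ell$, shows that $\gamma'\le m$ on the weights of each $E$ with $c_E\ne0$. Since $\gamma(\beta)<0$ implies $\gamma'(\beta)<0$ for $\beta\in\Delta$, property (a) gives the same bound on the weights of $L_\gamma(E)$. Hence it holds on $\supp f_{i+1}$, and the claim follows by induction.
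\end{proof}

\begin{proof}[Proof of Theorem 1 for Lie superalgebras]
Clearly $K(\g)\subset\bigcap_\ell K(\g_\ell)$. Let $f$ belong to the intersection. The hyperplanes $\ell^\perp$ divide $\Hom(\Gamma,\mathbb R)$ into chambers. The relative interior of each wall contains an integral point $\gamma$, for which $\g_\gamma=\g_\ell$. Thus Lemma \ref{wall} attaches to each wall an expansion of $f$, which is $\gamma'$-bounded for all integral $\gamma'$ in the two adjacent chambers.

By Lemma \ref{unique}, two walls of the same chamber give the same expansion. Any two chambers are joined by a sequence of adjacent ones. So all the walls give one expansion, and it is $\gamma'$-bounded for every regular $\gamma'$.

By Lemma \ref{unique} again, its weights lie in the convex hull of $\supp f$ in $\Gamma\otimes\mathbb R$. This hull contains finitely many points of $\Gamma$. Therefore the expansion has finitely many terms and each is finite dimensional, so $f\in K(\g)$.

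For $K_\pm$ take one module from each pair $L,\Pi L$. For $K_-$ take $c_L\in\Z/2\Z$ when $L\cong\Pi L$. Since $L_\gamma(E)\cong\Pi L_\gamma(E)$ if and only if $E\cong\Pi E$, the proof is unchanged.
\end{proof}

\section{Ring $J(\g)$}

Fix a root line $\ell$, let $\alpha$ be as in the Introduction, and write $\g^j=\g^{j\alpha}$.

Suppose first that $\g_\ell$ is not solvable. We then call $\ell$ {\it reflective}. This happens exactly when $\ell$ contains a root of the reductive quotient of $\g_\ev$. A Levi subalgebra of the even part of $\g_\ell$ is a copy of $\sll$, with standard basis $e_+,t,e_-$. The semisimple element $t$ lies in some Cartan subalgebra, so after conjugation we may assume $t\in\h_\ev$. Choose the sign of $\alpha$ so that $\alpha(t)>0$, and define $\delta\in\ell$ by $\delta(t)=1$. In this notation $\mu=\lambda-\lambda(t)\delta$, which depends only on the string of $\lambda$.

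The subalgebra $\h$ is the centralizer of $t$ in $\g_\ell$, so it is preserved by
$$\theta=\exp(\ad e_+)\exp(-\ad e_-)\exp(\ad e_+).$$
Twisting by $\theta$ gives an involution $s_\ell$ of $K(\h)$ which fixes $K(\g_\ell)$. On $P_0$ it acts as the reflection $\lambda\mapsto\lambda-2\lambda(t)\delta$, and these reflections generate $W_0$.

If $\g_\ell$ is solvable, then $\alpha$ vanishes on the even part of $[\g^j,\g^{-j}]$ for $j\ne0$. Otherwise the subalgebra generated by the root spaces of $\g_\ell$ would contain an element acting invertibly on each of them, and would be perfect. So in this case too the numbers $r_j$ depend only on the string.

For a string $\Lambda=\lambda+\Z\alpha$ put $\Lambda_\C=\lambda+\C\alpha$. Let $K(\h)_\Lambda$ be the part of $K(\h)$ supported in $\Lambda$.

Suppose that $D_\Lambda\ne1$ and that $\rho$ is constant on $\Lambda_\C$. We show in Proposition \ref{cases} that there are then simple $\h$-modules $C_z$ of weights $\lambda+z\alpha$, $z\in\C$, realized on one superspace with an action polynomial in $z$. Such a {\it polynomial family} is unique up to isomorphism of its members and a simultaneous parity change. Indeed, for two families the sets where $\Hom(C_z,C'_z)\ne0$ and where $\Hom(C_z,\Pi C'_z)\ne0$ are Zariski closed and cover $\C$, so one of them is all of $\C$. Hence the rule
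$$e^{j\alpha}\cdot[C_z]=[C_{z+j}]$$
makes $K(\h)_\Lambda$ canonically a module over $\Z[\Pi][e^{\pm\alpha}]$. When $d=1$ this is the usual multiplication.

\medskip
{\bf Definition.} The set $J(\g)$ consists of those $f\in K(\h)$ with support in $P_0$ which are fixed by $s_\ell$ for all reflective $\ell$ and satisfy, for every string $\Lambda$ with $D_\Lambda\ne1$,
\begin{equation}\label{J}
\begin{cases}
f_\Lambda\in D_\Lambda\cdot K(\h)_\Lambda&\text{if $\rho$ is constant on $\Lambda_\C$,}\\
D^+_\Lambda\mid\ch f_\Lambda&\text{otherwise.}
\end{cases}
\end{equation}
That $J(\g)$ is a ring will follow from Theorem 2.

\section{Representations in rank one}

In this section $\Delta\subset\Z\alpha$, so that $\g=\bigoplus\g^j$ with $\g^0=\h$. We do not need $\Delta$ to generate $\Z\alpha$. Fix a string $\Lambda$ and write $D=D_\Lambda$. The weight $\mu$ is a character of $\g_\ev$, so the form $B_\mu$ is $\g_\ev$-invariant.

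Every subalgebra $\p\supset\g_\ev$ is graded and has Cartan subalgebra $\p^0$. It has its own invariants $r_j(\p)$, $D(\p)$ and $\rho_\p$. We call $\p$
\begin{itemize}
\item {\it neutral} if $\alpha([\p_\od^j,\p_\od^{-j}])=0$ for all $j\in\Z$;
\item {\it coisotropic} if, for every $\nu\in\Lambda_\C$, the space $\p_\od$ contains its $B_\nu$-orthogonal complement in $\g_\od$.
\end{itemize}
If $\p$ is neutral, then $B_\nu$ on $\p_\od$ does not depend on $\nu\in\Lambda_\C$, and there are one-dimensional $\p^0$-modules $e^{z\alpha}$, $z\in\C$. A coisotropic subalgebra of a coisotropic subalgebra is coisotropic.

\begin{lemma}\label{basic}
Let $\p\supset\g_\ev$ be a subalgebra and put $n_j=\dim(\g/\p)^j$.

1) If $\p$ is not neutral, then $\g=\p+\h$.

2) If $\p$ is coisotropic, then
\begin{equation}\label{ranks}
r_j=r_j(\p)+n_j+n_{-j}\qquad(j>0),
\end{equation}
and $\rho=\rho_\p+2n_0$ on $\Lambda_\C$. Moreover, $\Ind_{\p^0}^\h$ sends simple modules with weights in $\Lambda_\C$ to simple modules.

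3) For a finite dimensional $\p$-module $M$,
$$[\Ind_\p^\g M]=\Ind_{\p^0}^\h\Big([M]\prod_{j\ne0}(1+\Pi e^{j\alpha})^{n_j}\Big).$$
\end{lemma}

\begin{proof}
1) The $\p$-module $\g/\p$ is purely odd. So it is killed by $\p_\od$, and hence by $[\p_\od,\p_\od]$. An element $z\in\h_\ev$ with $\alpha(z)\neq0$ acts invertibly in all non-zero degrees, and the claim follows.

2) The kernel of $B_\nu$ on $\p_\od$ is $\p_\od^\perp$, and $\p_\od^\perp/\ker B_\nu$ is dual to $\g/\p$. This gives the ranks. Simplicity follows by comparing dimensions, using (A).

3) By 1), the product is either empty or $\p$ is neutral, so the formula makes sense. Let $F_k$ be the $\h$-submodule generated by the vectors $x_1\cdots x_iv$ with $i\le k$, $x_1,\dots,x_i\in\g$ and $v\in M$. Modulo $F_{k-1}$ the factors $x_1,\dots,x_k$ supercommute, and any factor from $\p$ or $\h$ can be moved to the right or left end and absorbed. Hence $F_k/F_{k-1}$ is a quotient of $\Ind_{\p^0}^\h(S^k(Y)\otimes M)$, where $Y=\g/(\p+\h)$ and $S^k$ is the supersymmetric power. Counting total dimensions shows that all these quotient maps are bijective. Finally, the composition factors of the $\p^0$-module $Y$ are odd and one-dimensional.
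\end{proof}

\begin{lemma}\label{reduce}
Every simple finite dimensional $\g$-module $L$ with weights in $\Lambda$ has the form $\Ind_\p^\g L'$, where $\p$ is coisotropic and the image $\bar\p$ of $\p$ in $\End L'$ satisfies one of the following conditions.

(i) $\bar\p=\bar\p^0$. In this case $L'$ is a simple $\p^0$-module and $D(\p)=1$.

(ii) $\bar\p\ne\bar\p^0$, and every abelian ideal of $\bar\p$ consists of scalars. In this case all $\nu\in\Lambda_\C$ descend to $\bar\p_\ev$.
\end{lemma}

\begin{proof}
Among the coisotropic subalgebras from which $L$ is induced, take $\p$ of minimal dimension. The module $L'$ is simple.

If $\bar\p=\bar\p^0$, then $L'$ has a single weight, which vanishes on $[\p_\od^j,\p_\od^{-j}]$ for $j\ne0$. This weight can be taken as $\mu$, so $D(\p)=1$.

Let $\bar\p\ne\bar\p^0$. Let $\fa$ be an abelian ideal of $\bar\p$, and let $\tilde\fa$ be its preimage in $\p$. Elements of $\tilde\fa_\ev$ act nilpotently on $\bar\p$, so $\alpha$ vanishes on $\tilde\fa\cap\h_\ev$. Therefore all $\nu\in\Lambda_\C$ have the same restriction $\chi$ to $\tilde\fa_\ev$, and $\chi(x)$ is the only eigenvalue of $x\in\tilde\fa_\ev$ on $L'$. For $\fa=0$ this shows that $\nu$ descends. In general, extend $\chi$ by zero on odd elements and put
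$$L''=\{v\in L':av=\chi(a)v\text{ for all }a\in\fa\},\qquad \p''=\{x\in\p:\chi([x,\tilde\fa])=0\}.$$
Then $L''$ is a non-zero $\p''$-module. On even elements $\chi$ is proportional to the trace, so $\p''\supset\g_\ev$. For each $B_\nu$, the space $\p''_\od$ is the orthogonal complement in $\p_\od$ of the isotropic subspace $\tilde\fa_\od$. Hence $\p''$ is coisotropic.

Choose a basis $x_1,\dots,x_n$ of $\p_\od$ modulo $\p''_\od$, and elements $a_i\in\fa_\od$ with $\chi([a_i,x_k])=\delta_{ik}$. Filter $\Ind_{\p''}^\p L''$ by degree in the $x_k$. Induction on the degree shows that $a-\chi(a)$ lowers the filtration for all $a\in\fa$, and that $a_i$ acts on the associated graded space as $\partial/\partial x_i$. So every non-zero submodule meets $L''$, and the natural surjection $\Ind_{\p''}^\p L''\to L'$ is injective. By minimality $\p''=\p$. Thus $L''=L'$, and $\fa$ consists of scalars.
\end{proof}

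\begin{lemma}\label{terminal}
In case (ii) assume that $\g$ is solvable or that $\p$ is not neutral. Let $Z$ be the space of scalars in $\bar\p$. Then $\bar\p=\q\oplus V$, where $\q\supset\bar\p_\ev$ is an ideal and $V$ is odd, of degree zero and of dimension at most one. Moreover $[\q,V]=0$, $[V,V]\subset Z$, and $\q/Z$ is a non-zero semisimple Lie superalgebra. In particular, (ii) does not occur for solvable $\g$.
\end{lemma}

\begin{proof}
Let $I\supset Z$ be an ideal of $\bar\p$ with $[I,I]\subset Z$. Its centre is an abelian ideal, so it equals $Z$. The centre contains $I_\ev$, because commutators of even operators are traceless. Thus $I=Z\oplus V$ with $V$ odd, and the bracket is a non-degenerate invariant symmetric form on $V$.

We claim that $\g_\ev$ acts on $V$ through a solvable Lie algebra. This is clear if $\g$ is solvable, so let $\p$ be non-neutral. Since $[\bar\p_\od,V]\subset Z$, the space $[\p_\od,\p_\od]$ kills $V$. Hence $V$ has degree zero, and $\g_\ev$ acts on it through a quotient of $\h_\ev$.

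If $\dim V\ge2$, Lie's theorem gives an invariant isotropic line in $V$. Together with $Z$ it spans a non-scalar abelian ideal, which is impossible. So $\dim V\le1$, $V$ has degree zero, and $[\bar\p_\ev,V]=0$.

Now take $I$ maximal and let $\q$ be the centralizer of $V$. Then $\bar\p=\q\oplus V$. If $I'/Z$ is an abelian ideal of $\q/Z$, then maximality of $I$ applied to $I+I'$ gives $I'=Z$. Finally, $\q\ne Z$ because $\bar\p\ne\bar\p^0$.
\end{proof}

\begin{lemma}\label{ss}
Let $\fa\ne0$ be a semisimple Lie superalgebra with proportional roots. Then $\fa=(\s\otimes A)\rtimes\fd$, where $\s$ is $\sll$ or $\osp$, $A$ is a Grassmann algebra, $\fd\subset\Der A$ is transitive, and $\fd_\ev$ acts nilpotently on $A$. Any given Levi subalgebra of $\fa_\ev$ may be taken to be $\s_\ev\otimes1$.
\end{lemma}

\begin{proof}
The semisimple rank of $\fa_\ev$ is at most one, and simple superalgebras have non-solvable even parts. So there is one summand $\s\otimes A$ in (B), and by Kac's list $\s$ is $\sll$, $\osp$ or $\mathfrak{sl}(2|1)$. The last is excluded, since its maximal torus acts semisimply on $\fa$ with non-proportional weights. The other two have only inner derivations, which gives the decomposition. The centralizer $t\otimes A+\fd$ of $t$ is a Cartan subalgebra of $\fa$. It is nilpotent, so $\fd_\ev$ acts nilpotently on $A$. The last claim follows from the conjugacy of Levi subalgebras.
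\end{proof}

\begin{proposition}\label{cases}
Suppose that $D\ne1$. Let $L$ and $\p$ be as in Lemma \ref{reduce}. Then one of the following holds.

(I) The subalgebra $\p$ is neutral, $\rho$ is constant on $\Lambda_\C$, a polynomial family $C_z$ exists, and $\Ind_{\p^0}^\h:K(\p^0)_\Lambda\to K(\h)_\Lambda$ commutes with $e^\alpha$.

(II) The superalgebra $\g$ is not solvable, $\rho$ is not constant on $\Lambda_\C$,
$$D=1+\Pi e^{-2\delta},\qquad s_\ell[C(\mu)]=\Pi[C(\mu)],$$
and there is a neutral subalgebra $\p'$ with $\g=\p'+\h$ and $D(\p')=D$.
\end{proposition}

Some such $L$ always exists: induce from $\g_\ev$ a finite dimensional module with weights in $\Lambda$ and take a composition factor. Which case occurs depends only on $\Lambda$, since the cases are distinguished by $\rho$.

\begin{proof}
Let $\p$ be neutral. Then $\rho$ is constant by Lemma \ref{basic}. If $C'$ is a simple $\p^0$-module of weight $\lambda$, then $C_z=\Ind_{\p^0}^\h(C'\otimes e^{z\alpha})$ is a polynomial family. This gives (I).

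Let $\p$ be non-neutral. Then $\g=\p+\h$ and $D(\p)=D\ne1$. So we are in case (ii), $\g$ is not solvable, and Lemmas \ref{terminal} and \ref{ss} give $\q/Z=(\s\otimes A)\rtimes\fd$ with $\sll=\s_\ev\otimes1$. Let $\fk$ be the sum of the non-trivial $\sll$-isotypic components of $\bar\p$. It lies in $\q$ and maps bijectively onto $\s\otimes A$. The character $\mu$ vanishes on $\fk_\ev$.

Suppose that $\s=\osp$. By complete reducibility, $\s$ lifts to a subalgebra of $\q$. The space $[\s,\bar\p]$ is then a sum of adjoint $\s$-modules, so it lies in $\fk$. Therefore $\s_\od$ lies in the kernel of $B_\mu$ on $\bar\p_\od$, and the subalgebra $\g_\ev+\ker(B_\mu|_{\p_\od})$ of $\p$ is not neutral. By Lemma \ref{basic} it contains $\p^j$ for all $j\ne0$. This means $D(\p)=1$, a contradiction.

Thus $\s=\sll$. All odd elements of non-zero degree lie in $\fk_\od=\sll\otimes A_\od$, and by $\sll$-invariance
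$$B_\mu(a\otimes\psi,b\otimes\psi')=\operatorname{tr}(ab)\,\omega(\psi,\psi')$$
for a non-zero symmetric form $\omega$ on $A_\od$. Invariance under $\fk_\ev$ gives $\omega(\varphi\psi,\psi')=\omega(\psi,\varphi\psi')$ for $\varphi\in A_\ev$. So $\ker\omega$ is an $A_\ev$-module.

An element $\partial\in\fd_\od\subset\q_\od$ is $\sll$-invariant, hence orthogonal to $\fk_\od$. For $u\in\fk_\ev$ and $w\in\fk_\od$ we have $[u,w]\in\fk_\od$, so
$$B_\mu([u,\partial],w)=-B_\mu(\partial,[u,w])=0 .$$
This says that $\partial\varphi\in\ker\omega$ for all $\varphi\in A_\ev$. Suppose that $A$ has generators $\xi_1,\dots,\xi_m$ with $m\ge2$. By transitivity, the elements $\partial(\xi_k\xi_i)$ include one with linear term $\xi_i$ for each $i$. Such elements generate $A_\od$ over $A_\ev$, which forces $\omega=0$. Hence $A=\C[\xi]$ has one generator, and $\fd$ is spanned by $\partial=\partial/\partial\xi$.

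We have obtained
$$\bar\p_\ev=\sll\oplus Z,\qquad\bar\p_\od=\sll\otimes\xi\oplus\C\partial\oplus V .$$
So $D=1+\Pi e^{-2\delta}$, and for $\p'$ we take the preimage of $\bar\p_\ev+\sll\otimes\xi$. The Gram matrix of $B_{\mu+z\delta}$ on $t\otimes\xi,\ \partial$ is $\left(\begin{smallmatrix}c&z\\z&c'\end{smallmatrix}\right)$, where $c\ne0$ and $c'$ are constants. The space $V$ is orthogonal to these vectors and carries a constant form. Therefore $\rho_\p$ is not constant, and neither is $\rho$.

Finally, the even part of $\bar\p^0$ is central in $\bar\p^0$. So a simple $\bar\p^0$-module $C'$ of weight $\mu$ is a module over the Clifford algebra of $B_\mu$. On $\bar\p^0_\od$ the automorphism $\theta$ is the orthogonal reflection in the non-isotropic vector $t\otimes\xi$. Multiplication by this vector is an odd isomorphism from $C'$ to its $\theta$-twist. Since $\Ind_{\p^0}^\h C'$ is simple and $\theta$ preserves $\p^0$, we get $s_\ell[C(\mu)]=\Pi[C(\mu)]$.
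\end{proof}

\begin{proposition}\label{solv}
If $\g$ is solvable, then the classes of the simple finite dimensional $\g$-modules with weights in $\Lambda$ are exactly the elements $D\cdot[C]$, where $C$ is a simple $\h$-module with weight in $\Lambda$.
\end{proposition}

\begin{proof}
By Lemma \ref{terminal} we are in case (i) of Lemma \ref{reduce}, so $D(\p)=1$ and $L'$ is a simple $\p^0$-module. By \eqref{ranks}, the product in part 3) of Lemma \ref{basic} equals $D$ times a monomial in $\Pi$ and $e^\alpha$. Hence $[L]=D\cdot[C]$ with $C$ simple. (If $D=1$ the product is empty, and otherwise we use case (I).) Every $\lambda\in\Lambda$ is the highest weight of a module induced from a character of $\g_\ev$, so every $C$ occurs.
\end{proof}

Now let $\g$ be non-solvable, and let $\p$ be a neutral subalgebra. The ideal $[\p_\od,\p_\od]$ of $\g_\ev$ does not map onto $\sll$, so it lies in $\rad\g_\ev$. Therefore
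\begin{equation}\label{nb}
\n=\rad\g_\ev+\p_\od,\qquad\fb=\C t+\n
\end{equation}
are an ideal and a solvable subalgebra of $\p$ respectively. We have $\p=\sll\ltimes\n$, $\fb^0=\p^0$ and $D(\fb)=D(\p)$. All roots vanish on $\h_\ev\cap\rad\g_\ev$, so $\n$ is nilpotent by the theorems of Lie and Engel.

\begin{proposition}\label{div}
If $D\ne1$, then the class of every finite dimensional $\g$-module with weights in $\Lambda$ satisfies \eqref{J}.
\end{proposition}

\begin{proof}
By Proposition \ref{solv} we may assume that $\g$ is not solvable. It suffices to consider a simple module $L$. For any neutral $\p$, restriction to $\fb$ and Proposition \ref{solv} show that the classes of finite dimensional $\p$-modules with weights in $\Lambda$ lie in $D(\p)\cdot K(\p^0)_\Lambda$. In case (I), apply this to $L'$ and use parts 2) and 3) of Lemma \ref{basic}. In case (II), apply it to the restriction of $L$ to $\p'$.
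\end{proof}

Put $\kappa=\frac12\sum_{j>0}jr_j\alpha$, so that the extreme terms of $D$ differ in weight by $2\kappa$. Define $\kappa(\p)$ in the same way for a subalgebra $\p$.

\begin{proposition}\label{exist}
Let $\g$ be non-solvable. Every $\lambda\in\Lambda$ with $\lambda(t)\ge\kappa(t)$ is the highest weight of a finite dimensional $\g$-module.
\end{proposition}

\begin{proof}
We first find a module with highest weight $\mu+\kappa$.

If $D=1$, then $\mu$ is a character of the subalgebra $\p=\g_\ev+\ker B_\mu$, and $\g=\p+\h$. So $\Ind_\p^\g\mu$ has the single weight $\mu$.

If $D\ne1$, Proposition \ref{cases} provides a neutral subalgebra $\p$ satisfying \eqref{ranks}; in case (II) it is the one called $\p'$. With $\n$ and $\fb$ as in \eqref{nb}, let $N$ be a simple $\n$-module of generalized weight $\mu$. The group $SL(2)$ acts on $\n$ and fixes $\mu$. By the uniqueness in (A), it preserves the annihilator of $N$. So $\sll$ acts by even derivations on the image of $U(\n)$ in $\End N$, which is a simple associative superalgebra. Each such derivation is the commutator with a unique even element of trace zero. This extends $N$ to a $\p$-module.

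The module $N$ is simple over $\fb$, and its weights lie in $\mu+\Z\delta$. By Proposition \ref{solv} its extreme weights differ by $2\kappa(\p)$. By $\sll$-symmetry its highest weight is $\mu+\kappa(\p)$. The same symmetry gives $n_j=n_{-j}$. So by \eqref{ranks} the highest weight of $\Ind_\p^\g N$ is $\mu+\kappa$.

Next apply Lemma \ref{ss} to $\g/\rad\g$. The tensor product of the standard $\s$-module with $A$ is a $\g$-module with highest weight $\delta$. Tensoring with its powers, we obtain all the highest weights $\mu+\kappa+n\delta$, $n\ge0$. These include the required ones, because $\lambda(t)$ and $\kappa(t)$ are integers.
\end{proof}

\section{Proof of Theorem 2}

Fix a root line $\ell$ and a string $\Lambda$. Let $J_\Lambda$ be the group of $f\in K(\h)_\Lambda$ which satisfy \eqref{J} if $D_\Lambda\ne1$, and are fixed by $s_\ell$ if $\ell$ is reflective. We claim that
\begin{equation}\label{rankone}
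K(\g_\ell)\cap K(\h)_\Lambda=J_\Lambda .
\end{equation}
For solvable $\g_\ell$ this is Proposition \ref{solv}. Let $\ell$ be reflective. The left hand side is contained in the right hand side by Proposition \ref{div}.

Take a non-zero $f\in J_\Lambda$ with highest weight $\lambda$. Its support is symmetric about $\mu$, so $\lambda(t)\ge0$. We check that $\lambda(t)\ge\kappa(t)$.
\begin{itemize}
\item If $D_\Lambda=1$, then $\kappa=0$.
\item In case (I), $f$ is a multiple of $D_\Lambda$, whose extreme coefficients are invertible. So the extreme weights of $f$ differ by at least $2\kappa$.
\item In case (II), $\kappa(t)=1$. If $\lambda(t)=0$, then $f$ is supported at $\mu$, and \eqref{J} forces $\ch f=0$. So $f$ is an integer multiple of $(1-\Pi)[C(\mu)]$. Then $s_\ell f=-f$ and $f=0$, a contradiction.
\end{itemize}
By Proposition \ref{exist}, there is a simple finite dimensional $\g_\ell$-module $L$ with highest weight space $C(\lambda)$. Subtracting a combination of $[L]$ and $\Pi[L]$ from $f$, we stay in $J_\Lambda$ and lower the highest weight. Induction on $\lambda(t)$ proves \eqref{rankone}.

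Both $K(\g_\ell)$ and the conditions attached to $\ell$ decompose according to the cosets of $\Z\alpha$. Since $K(\g)$ is supported in $P_0$, formula \eqref{rankone} and Theorem 1 give
$$K(\g)\subset J(\g)\subset\bigcap_\ell K(\g_\ell)=K(\g).$$
This proves part 3).

Applying $\ch$ and $\sch$, we see that the maps in parts 1) and 2) take values in $J_\pm(\g)$. By Lemma \ref{unique} for $K_\pm$ they are injective. For surjectivity, Theorem 1 for $K_\pm$ again reduces us to a single string.

For reflective $\ell$, divisibility by $D_\Lambda^\pm$ and symmetry give $\lambda(t)\ge\kappa(t)$ for the highest weight. Its coefficient is divisible by $d(\lambda)$, so the induction above applies. For solvable $\g_\ell$ with $D_\Lambda=1$ we use Proposition \ref{solv} directly. If $D_\Lambda\ne1$, then $d$ is constant on $\Lambda$ and $D_\Lambda^\pm$ has leading coefficient $1$. So the coefficients of $f_\Lambda/D_\Lambda^\pm$ are divisible by $d$, and Proposition \ref{solv} applies again. This completes the proof.

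\section{Explicit description of the rings in examples}

We write $x_i=e^{\varepsilon_i}$ and $\lambda=\sum\lambda_i\varepsilon_i$.

\medskip
{\it Basic classical superalgebras.} Here $\h_\od=0$. On a reflective line, the pairing of the odd root spaces is proportional to $(\mu,\delta)=0$, so there is no divisibility condition. For an isotropic root $\alpha$ we have $r_1=\dim\g^\alpha$ if $(\lambda,\alpha)\ne0$, and $r_1=0$ otherwise. Thus \eqref{Jpm} says that $\sum(\lambda,\alpha)c_\lambda e^\lambda$ is divisible by $(e^\alpha-1)^{\dim\g^\alpha}$. This is the theorem of \cite{SV}, including the case $\mathfrak{psl}(2|2)$, where $\dim\g^\alpha=2$.

\medskip
{\it The strange series.} For $\p(n)$, only the roots $\varepsilon_i+\varepsilon_j$ with $i\ne j$ contribute, and $r_1=1$ exactly when $\lambda_i\ne\lambda_j$. This recovers \cite{IRS}.

For $\q(n)$ and $\alpha=\varepsilon_i-\varepsilon_j$, we have $r_1=1$ exactly when $\lambda_i+\lambda_j\ne0$. Part 1) of Theorem 2 gives the condition of \cite{Reif}. All these strings belong to case (II). So part 3) shows that, over $\Z$,
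$$K(\q(n))=\{f\in K(\h):\ s_\ell f=f\text{ for all }\ell,\quad\ch f\in J_+(\q(n)),\quad\supp f\subset P_0\}.$$

\medskip
{\it The superalgebra $W(n)$, $n\ge2$.} The only pairs of opposite odd roots are $\pm\varepsilon_i$, and $[\partial_i,\xi_i\xi_j\partial_j]=\xi_j\partial_j$ for $j\ne i$. So $r_1=1$ unless $\lambda_j=0$ for all $j\ne i$. The condition is that $f$ be congruent to an integer modulo $1-x_i$. Therefore
$$K_-(W(n))=\Z\oplus\prod_i(1-x_i)\cdot\Z[P_0]^{S_n}.$$

\medskip
{\it The simple superalgebra $H(2n)$, $n\ge2$.} Use Darboux coordinates $\xi_i,\eta_i$ and put $u_i=\xi_i\eta_i$. The Cartan subalgebra is spanned by monomials in the $u_i$, and weights from $P_0$ vanish on those of degree at least two. So among the odd roots only $\pm\varepsilon_i$ contribute. For them the pairing is $\pm\lambda(\varphi\psi)$ on polynomials $\varphi,\psi$ in the $u_j$, $j\ne i$, where constants count as zero. Its rank is $2$ unless $\lambda_j=0$ for all $j\ne i$, in which case it is $0$.

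Hence $f\equiv a+b(x_1-1)$ modulo $(x_1-1)^2$ with $a,b\in\Z$. Invariance under the simultaneous inversion of $x_1$ and $x_2$ forces $b=0$. Therefore
$$K_-(H(2n))=\Z\oplus\prod_i(2-x_i-x_i^{-1})\cdot\Z[P_0]^{W_0}.$$
The last two formulas may be compared with Serganova's study \cite{Serg} of the simple modules over these superalgebras.

\section{Supergroups in arbitrary characteristic}

Let $\Bbbk$ be algebraically closed, of characteristic different from $2$. Let $G$ be an affine algebraic supergroup over $\Bbbk$ with smooth connected even part $G_\ev$ and Lie superalgebra $\g$. Fix a maximal torus $T$, with character lattice $X$. Let $H$ be the centralizer of $T$. For a root line $\ell$, let $G_\ell$ be the centralizer of the codimension one subtorus on which $\ell$ vanishes. For $G$, Theorem 1 asserts that $K(G)=\bigcap_\ell K(G_\ell)$ in $K(H)$, and likewise for $K_\pm$.

We use the equivalence between supergroups and Harish-Chandra pairs \cite{MS}. Under it, a $G$-module is a superspace with compatible actions of $G_\ev$ and $\g$.

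\begin{proof}[Proof of Theorem 1 for supergroups]
Take $\Gamma=X$. A cocharacter $\gamma$ defines subgroups $N_\gamma^-$, $G_\gamma$, $N_\gamma^+$ with smooth connected even parts. On even parts, the product map $N_\gamma^-\times G_\gamma\times N_\gamma^+\to G$ is an open immersion \cite[Proposition 2.1.8]{CGP}. It is also bijective on odd tangent spaces. Hence
$$\Dist G=\Dist N_\gamma^-\otimes\Dist G_\gamma\otimes\Dist N_\gamma^+$$
for the algebras of distributions.

Define a weight module to be an $X$-graded $\Dist G$-module whose component of degree $\lambda$ is a finite dimensional rational $H$-module of $T$-weight $\lambda$. The triangular decomposition gives modules $L_\gamma(E)$ with the properties (a) and (b). Section 3 then applies word for word, once we know that every finite dimensional weight module $M$ is a rational $G$-module.

Since $G_\ev$ is connected, it is enough to integrate the action of $\Dist G_\ev$. Let $\gamma$ be regular. The action of $H_\ev$ is rational by definition. The algebra $\Dist(N_\gamma^\pm)_\ev$ is the graded dual of the coordinate ring of $(N^\pm_\gamma)_\ev$, and only finitely many of its components act non-trivially on $M$. So these two actions are rational as well.

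Multiplying the three actions, we obtain a morphism $\pi$ from the open cell of $G_\ev$ to $GL(M)$. Its Taylor expansion at $1$ is the given action. The identity $\pi(xy)=\pi(x)\pi(y)$ holds formally at $(1,1)$, hence as an identity of rational maps. The formula $\pi(x)=\pi(xy)\pi(y)^{-1}$ now shows that $\pi$ is regular everywhere, and it is the required representation.
\end{proof}

Assume now that $G_\ev$ is reductive, with Weyl group $W_0$, and that $H=T$. Assume also that an odd root proportional to an even root $\beta$ equals $\pm\beta/2$ and has multiplicity one. This class includes $GL(m|n)$, $SOSp(m|2n)$, $P(n)$ and the Chevalley supergroups of types $D(2,1;\zeta)$, $F(4)$ and $G(3)$.

For a line $\ell$ without even roots and a string $\Lambda=\lambda+\Z\alpha\subset X$, define $D_\Lambda^-$ by \eqref{D}. Here $r_j$ is the rank over $\Bbbk$ of the pairing $d\lambda([x,y])$ between $\g^{j\alpha}$ and $\g^{-j\alpha}$, where $d\lambda$ is the differential of $\lambda$.

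\begin{thm}
Under these assumptions the supercharacter map identifies $K_-(G)$ with the ring of all $f\in\Z[X]^{W_0}$ such that $D_\Lambda^-$ divides $f_\Lambda$ for every such string $\Lambda$.
\end{thm}

\begin{proof}
By Theorem 1 it suffices to find each $K_-(G_\ell)$.

Suppose that $\ell$ has no even roots. The even part of $G_\ell$ is $T$, and $[\g^\beta,\g^{\beta'}]=0$ for roots $\beta,\beta'\in\ell$ with $\beta+\beta'\ne0$. The Jacobi identity shows that the differentials of all roots in $\ell$ vanish on $[\g^\beta,\g^{-\beta}]$. So $r_j$ depends only on $\Lambda$, and on modules with weights in $\Lambda$ the odd part of $\g_\ell$ acts through the Clifford algebra of $d\lambda([x,y])$. The simple modules are exterior algebras on the negative root spaces modulo the kernel of this form, with an arbitrary highest weight $\lambda\in\Lambda$. Their supercharacters are $\pm e^\lambda D_\Lambda^-$.

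Suppose that $\ell$ contains an even root $\beta$. We show that every $\lambda$ with $\langle\lambda,\beta^\vee\rangle\ge0$ is a highest weight for $G_\ell$. This is classical if $\ell$ has no odd roots. Otherwise the odd part of $\g_\ell$ is the two-dimensional module with weights $\pm\beta/2$. If $\langle\lambda,\beta^\vee\rangle\ge1$, induce from the even part a module with highest weight $\lambda-\beta/2$. If $\langle\lambda,\beta^\vee\rangle=0$, then $d\lambda([x,y])$ is an invariant symmetric form on the two-dimensional module. It is therefore zero, and $\lambda$ is a character of $G_\ell$. Induction on $\langle\lambda,\beta^\vee\rangle$ now shows that $K_-(G_\ell)$ consists of all invariants of the reflection in $\beta$.
\end{proof}

For example, let $\operatorname{char}\Bbbk=p>2$, and use the standard coordinates $x_i,y_j$ on $T$. For $GL(m|n)$ and $SOSp(m|2n)$ we get
$$K_-(G)=\{f\in\Z[X]^{W_0}:\ f|_{x_1=y_1=u}\text{ involves only integer powers of }u^p\}.$$
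For $P(n)$ the substitution is $x_1=x_2^{-1}=u$. These rings have integer coefficients, and should be distinguished from the algebras of supersymmetric polynomials over $\Bbbk$ studied in \cite{GMZ}.

The supergroup $Q(n)$ can be handled similarly. By Brundan and Kleshchev \cite{BK}, the simple $H$-module of weight $\lambda$ has dimension $2^{\lceil h(\lambda)/2\rceil}$, where $h(\lambda)$ counts the $\lambda_i$ not divisible by $p$. Moreover, the highest weights of $Q(2)$ are those with $\lambda_1>\lambda_2$ or $\lambda_1=\lambda_2\in p\Z$.

Restrict a module to the subgroup with even part $T$ and odd part $\g_\od^{\alpha}\oplus\g_\od^{-\alpha}$, where $\alpha=\varepsilon_1-\varepsilon_2$. The Clifford algebra argument above shows that its character, after the substitution $x_1=-x_2=u$, involves only powers of $u^p$. For a polynomial with this property, no string is supported at a single weight with $\lambda_1=\lambda_2\notin p\Z$. So induction on $\lambda_1-\lambda_2$ and Theorem 1 apply. Thus $K_+(Q(n))$ consists of the symmetric Laurent polynomials with this property in which the coefficient of $x^\lambda$ is divisible by $2^{\lceil h(\lambda)/2\rceil}$.

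\section{Concluding remarks}

The proof of Theorem 1 shows more than was stated. When $f\in J(\g)$ is written as a combination of simple modules, all their weights lie in the convex hull of $\supp f$. Also, for regular $\gamma$, the highest weights of the finite dimensional simple modules are exactly the weights of maximal level in the supports of elements of $J(\g)$. So the dominant weights for every Borel subalgebra can be recovered from the ring, although they were not used to find it.

Three questions are not settled here. In positive characteristic the reduction to rank one holds for all connected supergroups with smooth even part, but we computed the rank one rings only in the cases of section 8. The classification in \cite{Z} contains further rank one supergroups. Disconnected supergroups are not covered, since their representations are not determined by weights. Finally, we have not addressed the problem, posed in \cite{SV}, of describing the ideal spanned by the projective modules.

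\end{document}
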